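# Biholomorphisms between smoothly bounded pseudoconvex domains in $\mathbb C^2$ extend smoothly to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every biholomorphism between bounded pseudoconvex domains with $C^\infty$ boundary in $\mathbb C^2$ extends to a $C^\infty$ diffeomorphism of the closures. We assume neither finite type nor any regularity of the $\bar\partial$-Neumann problem. In every dimension, we prove that a biholomorphism between such domains extends smoothly as soon as it extends continuously.

## 1. Introduction

Kohn [K2] and Khanh [Kh] gave sufficient conditions for local regularity of the Kohn Laplacian at points of infinite type. A main motivation for the regularity theory of $\bar\partial_b$ and $\bar\partial$ is the *mapping problem*: does every biholomorphism between smoothly bounded pseudoconvex domains extend smoothly to the boundary?

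Fefferman [F] proved this for strictly pseudoconvex domains. By Bell–Ligocka [BL] and Bell [B1], it holds whenever one of the domains satisfies Condition R, meaning that its Bergman projection preserves $C^\infty(\overline\Omega)$. Condition R is known under finite type or property (P) [C1], for plurisubharmonic defining functions [BS1], and, in $\mathbb C^2$, for Diederich–Fornæss index one [LS]; see also [S]. Diederich and Pinchuk [DP] settled the real-analytic case in $\mathbb C^2$, and Krantz [Kr] considered the problem under additional hypotheses.

Condition R fails on the worm domains in $\mathbb C^2$, as Christ [Ch] proved following Barrett [Ba]. To my knowledge, even continuous extension has remained open for general smooth pseudoconvex domains in $\mathbb C^2$.

Throughout, $\Omega,\Omega_1,\Omega_2$ are bounded pseudoconvex domains in $\mathbb C^n$ with $C^\infty$ boundary, and $F:\Omega_1\to\Omega_2$ is biholomorphic.

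**Theorem 1.** *If $n=2$, then $F$ extends to a $C^\infty$ diffeomorphism $\overline\Omega_1\to\overline\Omega_2$.*

**Theorem 2.** *For any $n$, if $F$ or $F^{-1}$ extends continuously to the closure, then $F$ extends to a $C^\infty$ diffeomorphism $\overline\Omega_1\to\overline\Omega_2$.*

I do not prove continuous extension for $n\ge3$.

**Outline.** Section 2 proves Theorem 2. The remaining sections prove that $F$ is Hölder continuous when $n=2$.

A maximum principle reduces the Hölder estimate to points where the Levi form is at least the distance $\delta$ to the boundary. Near such a point the boundary is strictly pseudoconvex over a distance $\delta^{1/2}\gg\delta$. There we reflect the normal–normal entry of $(F')^{-1}$, after multiplying it by a holonomy factor. Reflection leaves two possible growth rates (§5), and an extremal disc argument shows that in both cases the holonomy is negligible (§6). Section 7 deduces the estimate.

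**Notation.** We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if both $A\lesssim B$ and $B\lesssim A$. The function $\delta$ is a smooth defining function, positive in $\Omega$ and equal to the signed distance near $\partial\Omega$. Objects on $\Omega_j$ carry the index $j$, and those on $\Omega_2$ are tacitly composed with $F$. Put $G=F^{-1}$ and $u=\det F'$.

We use four published results.

* **(A)** [DF] There are $\eta\in(0,1)$ and a smooth positive function $h$ on $\overline\Omega$ such that $v=h\delta^\eta$ is plurisuperharmonic. The Hopf lemma then gives $\delta_1^C\lesssim\delta_2\lesssim\delta_1^{1/C}$.
* **(B)** [K1], [S, Chapter 5] For each $s\in\mathbb N$ there is $t>0$ such that the Bergman projection with weight $e^{-t|z|^2}$ is bounded on $W^s(\Omega)$.
* **(C)** [B1] Let $P$ be the Bergman projection of $\Omega_1$. For each $s$ there is $s'$ such that, for every entire $h$, we have $u\cdot(h\circ F)=P\varphi$ with $\|\varphi\|_{W^s}\lesssim\|h\|_{C^{s'}(\overline\Omega_2)}$.
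* **(D)** [B2] The map $F$ extends smoothly near each strictly pseudoconvex point of $\partial\Omega_1$.

## 2. Proof of Theorem 2

By symmetry, assume that $G$ extends continuously. Extend it further to a bounded continuous map on $\mathbb C^n$. Write
$$\partial_z^I(ue^{F\cdot\xi})=e^{F\cdot\xi}p_I(z,\xi),$$
where $p_I$ is a polynomial in $\xi$ of degree at most $|I|$. We prove by induction:

$(H_s)$ *The coefficients of $p_I$ lie in $L^2(\Omega_1)$ for $|I|\le s$.*

Since $\int|u|^2=\operatorname{vol}\Omega_2$, $(H_0)$ holds. Assume $(H_{s-1})$.

**Step 1: regularized norms.** For holomorphic $f$ and small $\varepsilon>0$, put
$$w_\varepsilon=\min(1,\delta_1/\varepsilon)^{2s},\qquad \|f\|_\varepsilon^2=\sum_{|I|\le s}\int|\partial^If|^2w_\varepsilon .$$
Then $\|f\|_\varepsilon\lesssim\|f\|_{W^s}$, and Cauchy's estimates give $\|f\|_\varepsilon\lesssim\varepsilon^{-s}\|f\|_{L^2}$.

Conversely, let $f_1$ be a $W^s$ extension of $f|_{\{\delta_1>\varepsilon\}}$, so that $\|f_1\|_{W^s}\lesssim\|f\|_\varepsilon$ uniformly in $\varepsilon$. The function $f_0=f-f_1$ vanishes for $\delta_1>\varepsilon$. Hardy's inequality along the normals gives
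$$\|f_0\|_{L^2}\lesssim\|\delta_1^s\nabla^sf_0\|_{L^2}\lesssim\varepsilon^s\|f\|_\varepsilon .$$
Hence any operator that has holomorphic values and is bounded on $L^2$ and $W^s$ is bounded for $\|\cdot\|_\varepsilon$, uniformly in $\varepsilon$.

**Step 2: an inequality with a free center.** Take $t$ from (B). Let $P_p$ be the Bergman projection with weight $e^{-t|z-p|^2}$. It is conjugate to $P_0$ by multiplication by $e^{tz\cdot\bar p}$. So it is bounded on $L^2$ and $W^s$, uniformly for $p$ in the bounded set $G(\mathbb C^n)$.

If $f=P\varphi$, then $P_p(e^{t|z-p|^2}(f-\varphi))=0$. Therefore
$$f=P_p\big((1-e^{t|z-p|^2})f\big)+P_p\big(e^{t|z-p|^2}\varphi\big).$$
Write $1-e^{t|z-p|^2}=\sum_j\chi_j(z,p)(z_j-p_j)$ with $\chi_j$ smooth. Step 1, applied to the operators $g\mapsto P_p(\chi_jg)$, gives
$$\|f\|_\varepsilon^2\le C_0\Big(\sum_{|I|\le s}\int|z-p|^2|\partial^If|^2w_\varepsilon+\|f\|^2_{W^{s-1}}+\|\varphi\|^2_{W^s}\Big).\tag{2.1}$$

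**Step 3: Gaussian averaging.** For large $K$, apply (2.1) with $f=f_\xi=ue^{KF\cdot\bar\xi}$ and $p=G(\xi)$. Integrate against $d\mu=e^{-K|\xi|^2}dV(\xi)$. The last two terms have finite integrals, by $(H_{s-1})$ and (C). Moreover,
$$|\partial^If_\xi|^2d\mu=e^{K|F|^2}|p_I(z,K\bar\xi)|^2e^{-K|\xi-F(z)|^2}dV(\xi).\tag{2.2}$$
By orthogonality of monomials, the mean of $|\xi-F(z)|^2$ for the measure (2.2) is at most $(n+s)/K$, whatever the coefficients of $p_I$ are.

Continuity of $G$ gives $|z-G(\xi)|^2\le\theta+C_\theta|\xi-F(z)|^2$ for every $\theta>0$. Thus
$$\int\|f_\xi\|_\varepsilon^2\,d\mu\le C_0\Big(\theta+C_\theta\frac{n+s}K\Big)\int\|f_\xi\|_\varepsilon^2\,d\mu+C_K .$$
The left side is finite. Choose $\theta$, and then $K$, so that the first term on the right can be absorbed. Let $\varepsilon\to0$. Since $F$ is bounded, (2.2) gives $(H_s)$.

**Step 4: conclusion.** The coefficients of degree at most one show that $u$ and $uF$ are smooth on $\overline\Omega_1$. The function $u(\partial F_j/\partial z_k)^s$ is also a coefficient. Being holomorphic and in $L^2$, it is $O(\delta_1^{-n})$.

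Since $|u|=|\det G'|^{-1}\gtrsim\delta_2^n\gtrsim\delta_1^{Cn}$, taking $s$ large gives $|F'|\lesssim\delta_1^{-1/2}$. So $F$ extends continuously, and the same argument applies to $G$. In particular $\det G'$ is bounded, so $|u|\gtrsim1$ and $F=(uF)/u$ is smooth on $\overline\Omega_1$. By symmetry $G$ is smooth on $\overline\Omega_2$. ∎

## 3. Holomorphic discs in one domain

From now on $n=2$, and we work near the boundary.

### 3.1 The holonomy form

Let $N\in\mathbb C^2$ be the gradient of $\delta$, and let $L$ be the unit vector orthogonal to $N$ with $\det(N,L)=1$. Write $X=X_NN+X_LL$. Then $X_N=2\partial\delta(X)$, and we put $\ell(X)=X_L$. Regarding $N$ as a $(1,0)$ field, let $\mathbf n=N+\bar N$ be the real unit normal.

There are a smooth real function $\lambda$ and a smooth $(1,0)$-form $a$ such that
$$\partial\bar\partial\delta=-\lambda\,\ell\wedge\bar\ell+\partial\delta\wedge\bar a+a\wedge\bar\partial\delta .$$
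On $\partial\Omega$ we have $\lambda\ge0$, so $\sqrt\lambda$ is Lipschitz there. Let $\lambda^0(p)$ be the value of $\lambda$ at the boundary point nearest to $p$. Put
$$\alpha=a+\bar a,\qquad\vartheta=\partial\delta-\delta a,\qquad\Theta=\partial\bar\vartheta-a\wedge\bar\vartheta .$$
If $\alpha=d\sigma$ were exact, we would have $\Theta=e^\sigma\partial\bar\partial(e^{-\sigma}\delta)$. The form $\alpha$ is essentially D'Angelo's form. Its closedness on Levi null directions is due to Boas and Straube [BS2].

**Lemma 1.** *We have $\Theta=-\lambda\ell\wedge\bar\ell+O(\delta)$, and*
$$\Theta(L,\bar L)=-\lambda^0+O(\delta\sqrt{\lambda^0}+\delta^2),\qquad d\alpha(L,\bar L)=O(\sqrt{\lambda^0}+\delta).$$

*Proof.* Direct computation gives $\Theta=-\lambda\ell\wedge\bar\ell+\delta\Xi$, where $\Xi=a\wedge\bar a-\partial\bar a$, and
$$\partial\Theta-a\wedge\Theta=-\partial a\wedge\bar\vartheta .$$
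Evaluate this on $(N,L,\bar L)$ at a boundary point. The right side vanishes, so
$$\Xi(L,\bar L)=2N\lambda+O(\lambda)=\mathbf n\lambda+O(\sqrt\lambda).$$
Now use $\lambda=\lambda^0+\delta\,\mathbf n\lambda+O(\delta^2)$ and $d\alpha(L,\bar L)=-2i\operatorname{Im}\Xi(L,\bar L)$. ∎

**Lemma 2.** *Let $\phi_\nu$ be holomorphic maps into $\Omega$, defined on sets exhausting a convex domain $U\subset\mathbb C^k$. Suppose $\delta(\phi_\nu(o))\to0$ for some $o\in U$. Along a subsequence, $\phi_\nu\to\phi_\infty:U\to\partial\Omega$, and the following hold.*

*(a) There is a real function $\sigma_\infty$ with $d\sigma_\infty=\phi_\infty^*\alpha$ and $\sigma_\infty(o)=0$.*

*(b) For constants $c_\nu>0$, put $f_\nu=e^{-\sigma_\infty}\delta(\phi_\nu)/c_\nu$. A subsequence either tends to $\infty$ locally uniformly, or converges almost everywhere to a plurisuperharmonic $f\ge0$. In the second case $\liminf\min_Kf_\nu\ge\min_Kf$ for every compact $K$.*

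*(c) If $U=\mathbb D$, $o=0$ and $N_\nu\to N(\phi_\infty(0))$, there are locally bounded holomorphic vectors $V_\nu$ with $V_\nu(0)=N_\nu$ such that*
$$\delta(\phi_\nu+zV_\nu)=\delta(\phi_\nu)+e^{\sigma_\infty}\operatorname{Re}z+o(|z|)$$
*locally uniformly as $\nu\to\infty$ and $z\to0$.*

*Proof.* By (A) and the minimum principle, $\delta\circ\phi_\infty=0$. So the image of $d\phi_\infty$ lies in $\mathbb CL$, and $\lambda\circ\phi_\infty=0$ wherever $d\phi_\infty\ne0$. Lemma 1 gives (a).

Lemma 1 also gives $\operatorname{Re}\Theta(X,\bar X)\le C(\delta^2|X|^2+\delta|X_N||X|)$. Since $\phi_\nu^*a\to\partial\sigma_\infty$ with all derivatives, for unit vectors $X$ we get
$$\partial\bar\partial f_\nu(X,\bar X)\le o(1)\big(f_\nu+|\partial f_\nu(X)|\big).$$
Fix $\theta\in(0,1)$ and a compact set. There $f_\nu^\theta e^{-|\zeta|^2/M}$ is plurisuperharmonic if $M$, and then $\nu$, is large: the term $-\theta(1-\theta)|\partial\log f_\nu|^2$ absorbs the gradient terms. Let $\theta\to1$ and $M\to\infty$ diagonally. Compactness for plurisuperharmonic functions and Hartogs' lemma give (b).

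The formula for $\partial\bar\partial\delta$ shows that the nonvanishing covector $\xi=2e^{-\sigma_\infty}(\partial\delta)\circ\phi_\infty$ is holomorphic. Choose a holomorphic $V$ with $\xi(V)=1$ and $V(0)=N(\phi_\infty(0))$. Then $V_\nu=V-V(0)+N_\nu$ satisfies (c). ∎

### 3.2 Polydiscs

We use Catlin's polydiscs [C2], truncated so that finite type is not needed. Fix an integer $m\ge2$; constants may depend on $m$.

For each $p$ there is a unique polynomial $h_p(w)=\sum_{j=2}^mh_jw^j$ such that the automorphism
$$\Phi_p(z,w)=p+wL(p)+(z+h_p(w))N(p)$$
of $\mathbb C^2$ satisfies
$$\delta(\Phi_p(0,w))=\delta(p)-\sum_{j,k\ge1,\ j+k\le m}c_{jk}(p)w^j\bar w^k+O(|w|^{m+1}).$$
Here $c_{11}=\lambda$. For small $d>0$, define $\tau=\tau(p,d)>0$ by
$$\tau^m+\sum|c_{jk}(p)|\tau^{j+k}=d.\tag{3.1}$$
Put $\Phi_{p,d}(z,w)=\Phi_p(dz,\tau w)$, $Q(p,d)=\Phi_{p,d}(\mathbb D^2)$, $\tau(p)=\tau(p,\delta(p))$, and
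$$\|X\|=\frac{|X_N|}{\delta(p)}+\frac{|X|}{\tau(p)}\qquad\text{for a vector }X\text{ at }p.$$
Extend this norm continuously to all of $\Omega$. From (3.1),
$$\delta^{1/2}\lesssim\tau\le\delta^{1/m},\qquad|\lambda|\tau^2\le\delta,\qquad\tau(p,d')\ge(d'/d)^{1/2}\tau(p,d)\quad(d'\le d).\tag{3.2}$$
Together with Lemma 1, this gives
$$|d\alpha(X,X')|\lesssim\delta^{1/2}\|X\|\,\|X'\|.\tag{3.3}$$

As $d\to0$, the functions $d^{-1}(\delta\circ\Phi_{p,d}-\delta(p))$ subconverge in $C^\infty_{\rm loc}$ to $\operatorname{Re}z-P(w)$. Here $P$ is a polynomial without harmonic terms, and $P=0$ only if $\tau^m/d\to1$. In particular, $\delta\approx\delta(p)$ on $\Phi_{p,\delta(p)}(\frac14\mathbb D^2)$.

For $q\in Q(p,d)$ and a vector $X$ at $q$,
$$\tau(q,d)\approx\tau(p,d),\qquad|(\Phi_{p,d}^{-1})_*X|\approx\frac{|X_N|}d+\frac{|X|}{\tau(p,d)}.\tag{3.4}$$
The second relation follows from the form of the limit. For the first, let $w_q$ be the limiting $w$-coordinate of $q$. By uniqueness of the normalization, $d^{-1}\sum c_{jk}(q)\tau(p,d)^{j+k}w^j\bar w^k$ tends to the nonharmonic part of $P(w_q+w)$, which vanishes only if $P$ does.

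The next proof uses Brody's reparametrization, as Berteloot [Be] did in finite type.

**Lemma 3.** *Every holomorphic $\phi:\mathbb D\to\Omega$ satisfies $\|\phi'(0)\|\lesssim\delta(\phi(0))^{-1/m}$.*

*Proof.* Put $M(X)=\delta^{1/m}\|X\|$. If the lemma fails, reparametrization gives maps $\phi_\nu$ on discs exhausting $\mathbb C$, with $M(\phi_\nu'(0))=1$ and $M(\phi_\nu')\le2$. Since $\Omega$ is bounded, $\phi_\nu'(0)\to0$. Hence $d=\delta(\phi_\nu(0))\to0$.

Put $\psi_\nu(\zeta)=\phi_\nu(d^{1/m}\zeta)$. Then $\|\psi_\nu'(0)\|=1$ and $|\psi_\nu'(0)|=o(d^{1/m})$. By (3.4), on a fixed small disc the maps $\Phi_{\psi_\nu(0),d}^{-1}\circ\psi_\nu$ subconverge to a map $(z,w)$ with nonzero derivative at $0$.

The positive superharmonic functions $v(\psi_\nu)/v(\psi_\nu(0))$ subconverge to a nonnegative superharmonic function on $\mathbb C$, which must be constant. So $\operatorname{Re}z=P(w)$.

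If $w'(0)\neq0$, then $P$ is harmonic, hence zero. Thus $\tau/d^{1/m}\to1$, which forces $w'(0)=0$. So $w'(0)=0$, and then $z'(0)=0$ too. This is a contradiction. ∎

### 3.3 Estimates up to subpolynomial factors

We shall argue with sequences $\varepsilon=\varepsilon_\nu\to0$. All objects may depend on $\nu$, and we pass to subsequences freely. Put $\Lambda=\log(1/\varepsilon)$.

* $A\preceq B$ means $A\le e^{o(\Lambda)}B$. We write $A\asymp B$ if $A\preceq B\preceq A$.
* A quantity is *small* if it is $O(\varepsilon^c)$ for some fixed $c>0$.
* A number is *moderate* if it lies in $[\varepsilon^C,\varepsilon^{1/C}]$ for some fixed $C$. A point $p$ is moderate if $\delta(p)$ is.

Estimates on sets are uniform. Along a subsequence, a bounded positive quantity is either small or $\asymp1$.

At moderate points we take $m=m_\nu\to\infty$, so slowly that §3.2 applies and its constants are $\asymp1$. The bound in Lemma 3 then reads $\|\phi'(0)\|\preceq1$.

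Given $\gamma>0$, put $\varrho=1-\varepsilon^\gamma$. For a positive function $f$ with $\log f=O(\Lambda)$ on $|\zeta|\le\varrho$, define
$$[f]=\lim\frac1\Lambda\Big(\frac1{2\pi}\int_0^{2\pi}\log f(\varrho e^{i\theta})\,d\theta-\log f(0)\Big).$$
Then $[fg]=[f]+[g]$, and $[f]=0$ if $f\asymp1$ or if $\log f$ is harmonic.

**Lemma 4.** *Let $\phi:\mathbb D\to\Omega$ be holomorphic with values near $\partial\Omega$, and let $p=\phi(0)$ be moderate. Regard $\delta$ and $\tau$ as functions on $|\zeta|\le\varrho$.*

*(a) $(1-|\zeta|)^{1/\eta}\preceq\delta(\zeta)/\delta(0)\preceq(1-|\zeta|)^{-1/\eta}$.*

*(b) If $\tau(p)$ is small and $\gamma$ is sufficiently close to $0$, depending only on the sequence $p$, then $\tau$ is small on $|\zeta|\le\varrho$.*

*(c) $[\delta]\le2[\tau]$.*

*(d) If $\tau(p)$ is small and some holomorphic vector field $X$ along $\phi$ has $\|X\|\asymp1$, then $[\delta]\ge0$.*

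*Proof.* Around any point where $\delta\ge\varepsilon^C$, Lemma 3 gives a hyperbolic disc of radius $\asymp1$ on which $\delta$ changes by a bounded factor. Comparing $v\circ\phi$ with the Green function gives the lower bound in (a). Exchanging the two points gives the upper bound.

For the other parts, fix $c>0$ close to $0$ and put $d=\varepsilon^{-c}\delta(p)$. Suppose a point $o$ satisfies $\delta(o)\le d$ and $\tau(o,d)\le\varepsilon^c$. For $q\in Q(o,d)\cap\Omega$, the terms of (3.1) above some fixed degree contribute at most $d/2$. So there is a fixed $\beta\in(0,\eta]$ with $\tau(q)\preceq(\delta(q)/d)^\beta\tau(o,d)$. By (3.4),
$$|(\Phi_{o,d}^{-1})_*X|\preceq(\delta/d)^\beta\|X\|\quad\text{on }Q(o,d)\cap\Omega.\tag{3.5}$$
By Lemma 3, the image of a radius $[0,\varrho e^{i\theta}]$ having $o$ as either endpoint therefore stays in $Q(o,d)$, provided that
$$J(\theta)=\int_0^\varrho\Big(\frac{\delta(se^{i\theta})}d\Big)^\beta\frac{ds}{1-s}$$
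is small. If $\gamma<c\eta$, this holds for every $\theta$ by (a). Taking $o=p$ proves (b).

For general $\gamma$, (A) shows that the mean of $(\delta/d)^\beta$ on each circle is $O(\varepsilon^{c\beta})$. So, outside a set of angles of measure $o(1)$, $J(\theta)$ is small and $q=\phi(\varrho e^{i\theta})$ satisfies $\delta(q)\le d$. The exceptional angles do not affect $[\,\cdot\,]$.

For the other angles, either $\tau(p,d)$ and $\tau(q,d)$ both exceed $\varepsilon^c$, or the radius stays in one polydisc and they are comparable. In both cases (3.2) gives
$$\tau(q)\succeq\varepsilon^c(\delta(q)/d)^{1/2}\tau(p).$$
Letting $c\to0$ proves (c).

In (d), take $o=p$; then $\beta$ can be chosen independent of $c$. The function $\log|(\Phi_{p,d}^{-1})_*X|$ is subharmonic, is $O(\Lambda)$, and is at least $-(c+o(1))\Lambda$ at $0$. By (3.5), $\beta[\delta]\ge-c$. Let $c\to0$. ∎

Write $\zeta=x+iy$ and $B_r=\{|\zeta|<r,\ x>0\}$. We transfer $[\,\cdot\,]$ and Lemma 4 to $B_r$ by a conformal map sending $0$ to $r/2$. On the image of $|\zeta|\le\varrho$ we have $x\gtrsim\varepsilon^\gamma r$. On a fixed proportion of its boundary we have $x\lesssim\varepsilon^\gamma r$. Hence
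$$[x]<0.\tag{3.6}$$

### 3.4 A maximum principle

**Lemma 5.** *Let $h$ be plurisubharmonic on $\Omega$ with $h\le C\log(1/\delta)+C$, and let $s>0$. If $h+s\log\delta$ is bounded above on $\{\lambda^0\ge\delta\}$, then it is bounded above on $\Omega$.*

*Proof.* For $t>0$, put $\chi(\delta)=s\log\delta+C\log\frac\delta{\delta+t}$. The function $h+\chi(\delta)+K|z|^2$ attains its maximum in $\Omega$.

Where $\lambda^0<\delta$ we have $\lambda\lesssim\delta$. There the Levi form of $\chi(\delta)+K|z|^2$ in the direction $L$ is $K-\chi'(\delta)\lambda$, which is positive for a large $K$ independent of $t$. So the maximum is attained in $\{\lambda^0\ge\delta\}$ or in a fixed compact set. Let $t\to0$. ∎

## 4. Comparing the two domains

Given $\kappa>0$, Lemma 3 and (A) show that, for large fixed $m$,
$$\delta_1^\kappa\|X\|\lesssim\|F_*X\|\lesssim\delta_1^{-\kappa}\|X\|.\tag{4.1}$$
At moderate points, therefore,
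$$\|F_*X\|\asymp\|X\|,\qquad|u|\asymp\frac{\delta_2\tau_2}{\delta_1\tau_1}.\tag{4.2}$$

We shall differentiate estimates using the following observation.

**(I)** Let $f$ be a polynomial expression in smooth functions of $(z,F(z))$, derivatives of $F$, and entries of $(F')^{-1}$. Let $p$ be moderate, $\Phi=\Phi_{p,\delta_1(p)}$, $\varepsilon^C\le\rho\le\frac18$, and $A\ge\varepsilon^C$. If $|f\circ\Phi|\preceq A$ on $\rho\mathbb D^2$, then its derivatives of order $k$ are $\preceq A\rho^{-k}$ on $\frac\rho2\mathbb D^2$. In particular, $|df(X)|\preceq A\|X\|/\rho$ at $p$.

Indeed, by Cauchy's estimates all derivatives of $f\circ\Phi$ are $\preceq\varepsilon^{-C'}$, with $C'$ independent of the order. Interpolating with derivatives of arbitrarily high order gives (I).

Define
$$Y=(F')^{-1}N_2,\qquad b=\vartheta_1(Y),\qquad\nabla=d+F^*\alpha_2-\alpha_1,$$
where $\nabla$ acts on functions.

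**Lemma 6.** *With $\kappa$ as in (4.1), for every $(1,0)$ vector $X$,*
$$|b|\lesssim\delta_1^{1-\kappa}/\delta_2,\qquad\nabla_{\bar X}b=\overline{\Theta_1(X,\bar Y)}+O(\delta_1^{1-2\kappa}\|X\|).$$

*Proof.* The first bound follows from $|\vartheta_1(Y)|\lesssim\delta_1\|Y\|$. The definition of $\Theta$ gives
$$(\bar X\vartheta_1)(Y)=\overline{\Theta_1(X,\bar Y)}+\alpha_1(\bar X)b .$$
Put $Z=F_*X$. Differentiating $2\partial\delta_2(N_2)=1$ gives
$$\bar ZN_2=\big(-\alpha_2(\bar Z)+O(|Z_N|)\big)N_2+O(|Z|)L_2 .$$
The two error vectors have norm $\|\cdot\|$ at most $C\|Z\|$. Since $(F')^{-1}$ is holomorphic, two applications of (4.1) finish the proof. ∎

**Lemma 7.** *At a moderate point $p$, $\tau_1\asymp1$ if and only if $\tau_2\asymp1$.*

*Proof.* By symmetry, it suffices to exclude that $\tau_1(p)\asymp1$ while $\tau_2$ is small at $F(p)$. We may take $\varepsilon=\delta_1(p)$.

Put $\Delta(t)=\Phi_{p,\varepsilon}(0,t/8)$ and $\xi(t)=2(\partial\delta_1)_{\Delta(t)}(N_1(p))=1+o(1)$. By (3.3), there is a real function $\sigma$ on $\mathbb D$ with $\sigma(0)=0$ and $d\sigma=\Delta^*\alpha_1+O(\varepsilon^{1/3})$. The formula for $\partial\bar\partial\delta$ and (3.2) give
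$$\bar\partial(\log\xi-\sigma)=O(\varepsilon^{1/3}).$$
The Cauchy transform now provides a bounded holomorphic $h$ with $h(0)=1$ and $h\xi=e^\sigma+O(\varepsilon^{1/3})$.

Let $r=\varepsilon^{1-\gamma}$ with $0<\gamma<\frac13$, and put
$$\Psi(\zeta,t)=\Delta(t)+\zeta h(t)N_1(p).$$
Then $\delta_1\circ\Psi\approx\varepsilon+x$ on $B_r\times\mathbb D$. Since $|\partial_t\Psi(\zeta,0)|\asymp1$, Lemma 3 gives $\tau_1\asymp1$ and $\|\partial_t\Psi\|\asymp1$ along $t=0$.

Consider $\phi=F\circ\Psi(\cdot,0)$. It is also defined on the disc $|\zeta-r|<r+\varepsilon/2$. So, for $\gamma$ close to $0$, Lemma 4(b) shows that $\tau_2$ is small at $\phi(r/2)$. Lemma 4(d) on $B_r$, with $X=F_*\partial_t\Psi$, gives $[\delta_2]\ge0$. By Lemma 4(c), $[\delta_2\tau_2]\ge0$.

But $\log|u|$ is pluriharmonic, so (4.2) gives $[\delta_2\tau_2]=[\delta_1\tau_1]=[x]<0$. ∎

For $q\in\partial\Omega_1$, the *normal disc* at $q$ is
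$$\iota(\zeta)=q+\omega(\zeta)N_1(q),\qquad\zeta\in B_{r_0}.$$
Here $\omega(\zeta)=\zeta+O(|\zeta|^2)$ is conformal and is chosen so that $\iota$ maps $B_{r_0}$ into $\Omega_1$ and the diameter $x=0$ into $\partial\Omega_1$. By Kellogg's theorem, $r_0$ and the $C^2$ bounds on $\omega$ can be taken independent of $q$. Near $0$ we have $\delta_1\circ\iota\approx x$.

From now on $\phi=F\circ\iota$, and functions on $\Omega_1$ are pulled back by $\iota$.

**Lemma 8.** *If $r$ is moderate and $\gamma>0$, then $\delta_2|b|/\delta_1$ is not small on $B_{2r}\cap\{x\ge\varepsilon^{2\gamma}r\}$.*

*Proof.* Suppose it is. By (4.2), the matrix $\mathbf F$ of $F'$ in the coframes $(\vartheta_j/\delta_j,\ell_j/\tau_j)$ has entries $\preceq1$ and determinant of modulus $\asymp1$. The hypothesis says that $(\mathbf F^{-1})_{11}$ is small. So $\mathbf F_{22}$ is small and $|\mathbf F_{21}|\asymp1$. Since $\iota'=N_1+O(r)$, for $\gamma$ close to $0$ (which we may assume) this gives
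$$|\phi'|\asymp\tau_2/x .$$
On the other hand, $|\phi'_N|\preceq\delta_2/x$. So the complex direction of $\phi'$ is within $\varepsilon^{2c}$ of that of $L_2$, for some $c>0$.

On the disc of radius $\varepsilon^cx$ about $\zeta$, the map $\phi$ moves by $O(\varepsilon^cx|\phi'(\zeta)|+\varepsilon^{2c})$. The direction of $\phi'$, a holomorphic map to $\mathbb{CP}^1$, obeys the same bound. By Cauchy's estimate its derivative is $O(|\phi'|+\varepsilon^c/x)$. Thus
$$\Delta\log|\phi'|\lesssim|\phi'|^2+\varepsilon^{2c}/x^2 .$$
So $\log|\phi'|-C|\phi|^2+C\varepsilon^{2c}\log x$ is superharmonic. Taking $[\,\cdot\,]$ on $B_r$ gives $[\tau_2]\le[x]$.

However, Lemma 4(c) in both domains and (4.2) give
$$3[\tau_2]\ge[\delta_2\tau_2]=[\delta_1\tau_1]\ge\tfrac32[x].$$
Together these inequalities contradict (3.6). ∎

## 5. Reflection on a normal disc

By (3.3), Lemma 3 and (A), $|d\phi^*\alpha_2|\lesssim x^{c_0-2}$ near $0$, for some $c_0\in(0,1)$. Integrate $\phi^*\alpha_2$ along the lines $y=\text{const}$, starting from a fixed value of $x$. This gives a real function $\sigma$ with
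$$\sigma_x=\phi^*\alpha_2(\partial_x),\qquad|d\sigma-\phi^*\alpha_2|\lesssim x^{c_0-1}.\tag{5.1}$$
Put $\tilde\delta=e^{-\sigma}\delta_2$. Let $\mu(\zeta)$ be the minimum of $\tilde\delta$ on the closed unit ball about $\zeta$ in the hyperbolic metric $|d\zeta|/x$.

There is an absolute constant $c_1>0$ such that, for each $D$,
$$\mu(\zeta')\ge c_1e^{-\operatorname{dist}(\zeta,\zeta')}\mu(\zeta)\tag{5.2}$$
whenever $\operatorname{dist}(\zeta,\zeta')\le D$ and $|\zeta|\le r(D)$. Indeed, such an inequality holds for positive superharmonic functions on the half-plane, by comparison with the Green function. It passes to $\tilde\delta$ by (5.1) and Lemma 2(b), applied to the maps $\phi(iy+x\,\cdot)$.

At moderate points $\mu\asymp\tilde\delta$, by Lemma 4(a). Iterate (5.2) along geodesics with $D$ large. For moderate $\rho$, every $\kappa>0$ and all $\zeta\in B_{2\rho}$, we obtain
$$\tilde\delta(\zeta)\succeq(x/\rho)^{1+\kappa}\tilde\delta(\rho).\tag{5.3}$$
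If $x$ is also moderate, we obtain
$$x/\rho\preceq\tilde\delta(\zeta)/\tilde\delta(\rho)\preceq\rho/x.\tag{5.4}$$

The next argument is a quantitative form of the Lewy–Pinchuk reflection principle; compare [NWY].

**Proposition 9.** *Suppose $\lambda_1(q)\ge\varepsilon^{3/2}$. There are $\gamma\in(0,\frac14)$ and $j\in\{0,2\}$ such that, with $x_1=\varepsilon^{1-\gamma}$,*
$$\tilde\delta(x_1)/\tilde\delta(\varepsilon)\asymp(x_1/\varepsilon)^{1-j}.$$
*If $j=0$, then $e^\sigma b/g_0-1$ is small on $B_{2\varepsilon}$ for some number $g_0$.*

*Proof.* Let $r=\varepsilon^{1-\gamma_0}$, with $\gamma_0<\frac14$ to be chosen. Add a constant to $\sigma$ so that $\tilde\delta(r)=r$, and put $\tilde b=e^\sigma b$.

*Boundary values.* Since $\sqrt{\lambda_1}$ is Lipschitz and $r\ll\varepsilon^{3/4}$, the diameter of $B_{2r}$ is mapped to strictly pseudoconvex points. By (D), $F$ is smooth near them. So $\sigma$ is bounded there for each $\nu$, and $\delta_2=k\delta_1$ with $k$ smooth. By (5.3), $k>0$.

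On the boundary, $F^*\partial\delta_2=k\,\partial\delta_1$ and $\lambda_2|F_*L_1|^2=k\lambda_1>0$. Hence $F'$ is invertible and $b=1/(2k)$ there. Thus $\tilde b$ extends continuously to the diameter and is positive on it.

*Reflection.* By Lemma 1, (3.2) and (4.1), $|\Theta_1(\iota',\bar Y)|\lesssim x^{1/2-\kappa}/\delta_2$. Lemma 6, (5.1) and (A) then give
$$|\tilde b|\lesssim x^{1-\kappa}/\tilde\delta,\qquad|\bar\partial\tilde b|\lesssim x^{c_2}/\tilde\delta,\tag{5.5}$$
where $c_2\in(0,1)$ depends only on $F$. By (5.3), $|\bar\partial\tilde b|\preceq x^{c_2/2-1}$.

Extend $\tilde b$ by $\tilde b(-\bar\zeta)=\overline{\tilde b(\zeta)}$. The extension is continuous, so its $\bar\partial$ has no mass on the diameter. Subtracting the Cauchy transform gives
$$\tilde b=g+O(\varepsilon^{c_2/4}),\qquad g\text{ holomorphic on }|\zeta|<2r.$$
Take $\gamma_0<c_2/16$. The error is then small compared with $(\varepsilon/r)^2$.

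*Growth.* Let $M(\rho)=\max_{|\zeta|\le\rho}|g|$. We claim that
$$M(\rho)\asymp\rho/\tilde\delta(\rho)\qquad(\varepsilon\le\rho\le r).\tag{5.6}$$
By (5.4), $(\rho/r)^2\preceq\rho/\tilde\delta(\rho)\preceq1$, so the error term is negligible. The upper bound follows from (5.3), (5.5) and the mean value inequality, since $\kappa$ is arbitrary.

If the lower bound failed, (5.4) would make $|\tilde b|\tilde\delta/x$ small on $B_\rho\cap\{x\ge\varepsilon^c\rho\}$ for some $c>0$. This contradicts Lemma 8.

*The dominant term.* Write $g=\sum g_j(\zeta/r)^j$, so that $|g_j|\le M(r)\preceq1$. On $|\zeta|=\rho=\varepsilon^{1-s}$ with $0\le s\le\gamma_0/2$, the sum over $j\ge3$ is $\preceq(\rho/r)^3$. This is small compared with $M(\rho)$.

Pass to a subsequence on which $\Lambda^{-1}\log|g_j|$ converges in $[-\infty,0]$ for $j\le2$. The exponents of these three terms are affine in $s$ with distinct slopes. So one term strictly dominates for all $s$ in some interval $(0,\gamma]$.

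Since $\tilde b(\pm i\rho)>0$, its degree $j$ is not $1$. Now (5.6) gives the first assertion. If $j=0$, dominance at $s=\gamma$ gives the second. ∎

## 6. The holonomy is negligible

**Proposition 10.** *Let $x_1=\varepsilon^{1-\gamma}$ with $0<\gamma<1$. If $\tilde\delta(x_1)/\tilde\delta(\varepsilon)\asymp(x_1/\varepsilon)^{\pm1}$, then*
$$\int_\varepsilon^{x_1}|\phi'(x)|\,dx=o(\Lambda).$$

The idea is that otherwise we could enlarge an almost extremal disc in $\Omega_1$ by moving its image in the normal direction of $\Omega_2$.

*Proof.* The sign $\pm$ is fixed throughout. For $p\in\Omega_1$, let $R(p)$ be the supremum of $|\Delta'(0)|$ over holomorphic $\Delta:\mathbb D\to\Omega_1$ with $\Delta(0)=p$. Then $\tau_1/4\le R\lesssim1$ and $R\gtrsim\delta_1^{1/2}$.

Suppose that $\zeta,\zeta'\to0$, that $|\zeta'|\lesssim\operatorname{Re}\zeta$, and that $\operatorname{Re}(\zeta'-\zeta)\ge\frac12|\zeta'-\zeta|$. Then
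$$R(\iota(\zeta'))\ge(1-o(1))R(\iota(\zeta)).\tag{6.1}$$
To see this, take almost extremal discs $\Delta$ at $\iota(\zeta)$, and take $V$ from Lemma 2(c) with $V(0)=N_1(q)$. The maps $\Delta+(\omega(\zeta')-\omega(\zeta))V$ eventually send each compact subdisc into $\Omega_1$. The derivative at $0$ changes by $O(\operatorname{Re}\zeta)=o(R)$.

**Step 1: choice of scale.** Suppose the conclusion fails, and put $I=[\log\varepsilon,\log x_1]$. Since $x|\phi'(x)|\lesssim1$, there is $c>0$ such that
$$\mathcal A=\{s\in I:\ e^s|\phi'(e^s)|\ge c\}$$
has measure at least $c|I|$. Put
$$T(s)=\log R(\iota(e^s)),\qquad E_k(s)=\log\mu(e^{s\pm k})-\log\mu(e^s)-k .$$
We claim that there are $s_\nu\in\mathcal A$, numbers $k_\nu\to\infty$ and constants $K_i$ such that:

1. $T(s_\nu+k)-T(s_\nu)\to0$ uniformly for $|k|\le k_\nu$;
2. $E_k(s_\nu)\ge-C$ for $0\le k\le k_\nu$;
3. for each $i\in\mathbb N$, the set $s_\nu\pm[i,K_i]$ meets $\mathcal A$ when $\nu$ is large.

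At $s_0=\min\mathcal A$, Lemma 3 gives $\tau_2\asymp1$. By Lemma 7, $T(s_0)=o(\Lambda)$. By (6.1), $T=o(\Lambda)$ on the part of $I$ beyond $s_0$. There, for fixed $k$, the difference $T(s+k)-T(s-k)$ is at least $-o(1)$, and its mean is $o(1)$ by telescoping. So it is $o(1)$ outside a set of proportion $o(1)$.

By (5.2), $E_k\le C_0$ for each fixed $k$ and large $\nu$, with $C_0$ absolute. By hypothesis, the mean of $E_k$ over $I$ is $o(1)$. So $E_k\ge-C_1$ outside a set of proportion $c/4$, with $C_1$ independent of $k$. At such points $E_{k'}\ge-C_1-C_0$ for all $0\le k'\le k$.

Finally, consider the points $s\in\mathcal A$ for which $s\pm[i,K_i]$ misses $\mathcal A$. In any interval of length $K_i$ they lie within distance $i$ of each other. So their proportion in $I$ is eventually at most $2i/K_i$. Choose $K_i$ with $\sum2i/K_i<c/4$. A diagonal argument now proves the claim.

**Step 2: a bidisc.** Put $x_\nu=e^{s_\nu}$, $R_\nu=R(\iota(x_\nu))$ and $H=\{\operatorname{Re}\zeta>0\}$. Let $\Delta_\nu$ be almost extremal at $\iota(x_\nu e^{-k_\nu})$. With $V_\nu$ from Lemma 2(c), normalized by $V_\nu(0)=N_1(q)$, put
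$$\Psi_\nu(\zeta,t)=\Delta_\nu(t)+\big(\omega(x_\nu\zeta)-\omega(x_\nu e^{-k_\nu})\big)V_\nu(t).$$
These maps eventually send each compact subset of $H\times\mathbb D$ into $\Omega_1$, and $\Psi_\nu(\zeta,0)=\iota(x_\nu\zeta)$. By property 1 and (6.1), for each $\zeta\in H$,
$$|\partial_t\Psi_\nu(\zeta,0)|=(1+o(1))R_\nu,\qquad R(\Psi_\nu(\zeta,0))\le(1+o(1))R_\nu.\tag{6.2}$$

Apply Lemma 2 to $\phi_\nu=F\circ\Psi_\nu$, with $o=(1,0)$ and $c_\nu=e^{\sigma(x_\nu)}\mu(x_\nu)$. By (5.1),
$$f_\nu(\zeta,0)=(1+o(1))\,\tilde\delta(x_\nu\zeta)/\mu(x_\nu).$$
These restrictions do not tend to $\infty$ locally uniformly. So they subconverge almost everywhere to a finite limit. Since $s_\nu\in\mathcal A$, we can fix $\zeta_*$ near $1$ with
$$f_\nu(\zeta_*,0)=O(1),\qquad\partial_\zeta\phi_\infty(\zeta_*,0)\ne0.\tag{6.3}$$
In particular, $f_\nu$ subconverges to a plurisuperharmonic function $f$ on $H\times\mathbb D$.

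**Step 3: level curves.** Suppose $\operatorname{Re}\zeta_0\,|\partial_\zeta\phi_\infty(\zeta_0,0)|\ge c'>0$. Let $W$ be the linear form $\ell_2$ frozen at $\phi_\nu(\zeta_0,0)$. Since $\partial_\zeta\phi_\infty$ is complex tangent, $\operatorname{Re}\zeta_0\,|\partial_\zeta(W\circ\phi_\nu)|\ge c'/2$ at $(\zeta_0,0)$ for large $\nu$.

The maps $\phi_\nu$ are uniformly bounded. So the level curves of $W\circ\phi_\nu$ through the set
$$|\zeta-\zeta_0|<c''\operatorname{Re}\zeta_0,\qquad|t|<c''$$
are graphs $\zeta=\zeta(t)$ over $|t|<2c''$, with $|\zeta'(t)|\lesssim\operatorname{Re}\zeta_0$. Each is mapped into a small piece of a complex line uniformly transversal to $\partial\Omega_2$. The Schwarz lemma in that line, using an exterior tangent disc, gives
$$\Big|\frac d{dt}\phi_\nu(\zeta(t),t)\Big|\lesssim\delta_2\big(\phi_\nu(\zeta(t),t)\big)\qquad(|t|<c'').\tag{6.4}$$
Hence $f_\nu$ changes by a bounded factor along these curves. All constants depend only on $c'$ and $\Omega_2$.

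**Step 4: a lower bound on the whole disc.** By properties 2 and 3 and Step 3, there are $\rho_i\to\infty$ such that $f\gtrsim\rho_i$ on a neighborhood of $(\rho_i^{\pm1},0)$ of fixed hyperbolic size.

Put $\hat f(\zeta,t)=f(\zeta^{\pm1},t)$ and $A(t)=\inf_\zeta\hat f(\zeta,t)/\operatorname{Re}\zeta$. For almost every $t$, the Riesz representation on $H$ gives
$$\hat f(\rho\zeta,t)/\rho\to A(t)\operatorname{Re}\zeta\quad\text{in }L^1_{\rm loc}(H)\text{ as }\rho\to\infty.$$
So $A(t)>0$ for almost every $t$ near $0$.

Moreover, $A(t)\operatorname{Re}\zeta$ agrees almost everywhere with a plurisuperharmonic function. Its complex Hessian is semidefinite and has vanishing $\zeta\bar\zeta$ entry. The mixed entry therefore vanishes, so $A$ is a positive constant almost everywhere. Thus $\hat f\ge A\operatorname{Re}\zeta$ on $H\times\mathbb D$, and
$$\inf_{t\in\mathbb D}f(\zeta_*,t)>0.\tag{6.5}$$

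**Step 5: the contradiction.** Put $p_\nu=\Psi_\nu(\zeta_*,0)$. Apply Lemma 2(c) to the discs $\phi_\nu(\zeta_*,\cdot)$, obtaining $\tilde V_\nu$ with $\tilde V_\nu(0)=N_2(F(p_\nu))$. By (6.5) and Lemma 2(b), there is a fixed $c_3>0$ such that both maps
$$t\mapsto\phi_\nu(\zeta_*,t)+e\,c_3c_\nu t\,\tilde V_\nu(t),\qquad e\in\{1,-1\},$$
eventually send each compact subdisc into $\Omega_2$.

Composing with $G$ gives discs through $p_\nu$ with derivatives $\partial_t\Psi_\nu+e\,c_3c_\nu Y$. By (6.2) and the parallelogram law,
$$c_\nu|Y(p_\nu)|=o(R_\nu).\tag{6.6}$$

On the other hand, let $Z=\partial_t+O(1)\partial_\zeta$ be tangent to the level curve of Step 3 through $(\zeta_*,0)$. By (6.3) and (6.4), $(\phi_\nu)_*Z=O(c_\nu)N_2$. Hence $(\Psi_\nu)_*Z=O(c_\nu)Y(p_\nu)$.

But $|\partial_\zeta\Psi_\nu|=O(x_\nu)=o(R_\nu)$, so $|(\Psi_\nu)_*Z|=(1+o(1))R_\nu$. This contradicts (6.6). ∎

Since $|\sigma_x|\lesssim|\phi'|$, Propositions 9 and 10 together show that, whenever $\lambda_1(q)\ge\varepsilon^{3/2}$,
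$$\delta_2(\phi(x_1))/\delta_2(\phi(\varepsilon))\asymp(x_1/\varepsilon)^{1-j}.\tag{6.7}$$

## 7. Proof of Theorem 1

For a sequence $p\to\partial\Omega_1$, put $\varepsilon=\delta_1(p)$ and use the normal disc at the nearest boundary point $q$. Then $p=\iota(\varepsilon)+O(\varepsilon^2)$.

**Step 1: $\delta_2=\delta_1^{1+o(1)}$.** Let $\theta$ be the upper limit of $\log\delta_2/\log\delta_1$ at the boundary. By (A), $0<\theta<\infty$.

Apply Lemma 5 to $-\eta_2^{-1}\log(v_2\circ F)$. It shows that $\theta$ is attained along a sequence $p$ with $\lambda_1^0\ge\delta_1$. For this sequence,
$$\delta_2(\phi(\varepsilon))\asymp\varepsilon^\theta,\qquad\delta_2(\phi(x_1))\succeq x_1^\theta .$$
By (6.7), $\theta\le1-j\le1$. The same holds for $G$, which proves the claim.

Consequently $j=0$ always holds in (6.7), and $|b|\preceq1$ at moderate points.

**Step 2: the normal derivative of $b$.** There is $c\in(0,\frac12)$ such that
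$$|\nabla_{\mathbf n}b|\lesssim\delta_1^{c-1}\quad\text{on }\{\lambda_1^0\ge\delta_1^{3/2}\}.\tag{7.1}$$
Otherwise some sequence $p$ in this set satisfies $\varepsilon|\nabla_{\mathbf n}b(p)|\succeq1$.

Since $j=0$, Proposition 9 shows that $f=e^{\sigma-\sigma(\varepsilon)}b$ has small oscillation on $[\varepsilon/2,2\varepsilon]$. By (I), $|f''|\preceq\varepsilon^{-2}$ there. So $\varepsilon f'(\varepsilon)$ is small. By (5.1) and (I), $|f'(\varepsilon)-\nabla_{\mathbf n}b(p)|\preceq1$. This is a contradiction.

**Step 3: the Hölder estimate where $\lambda_1^0\ge\delta_1$.** We claim that $|F'|\lesssim\delta_1^{c'-1}$ on this set, for some $c'\in(0,1)$. Otherwise some sequence $p$ in it satisfies $|F'(p)|\asymp1/\varepsilon$.

By (4.2), $\tau_2\asymp1$ at $F(p)$. Lemma 7 gives $\tau_1(p)\asymp1$, so $|u(p)|\asymp1$. Hence $|(F')^{-1}|=|F'|/|u|\asymp1/\varepsilon$ at $p$. Also by (4.2), $|(F')^{-1}L_2|\preceq1$ and $|Y_N|\preceq1$. Therefore
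$$|Y_L(p)|\asymp1/\varepsilon.\tag{7.2}$$

Fix $\gamma>0$ with $2\gamma<c(1-\gamma)$, smaller than the exponent from Proposition 9. Put $x_1=\varepsilon^{1-\gamma}$, and let $p_x=q+xN_1(q)$ for $\varepsilon\le x\le x_1$.

Since $p\in Q(p_x,x)$, (3.4) gives $\tau_1\asymp1$ on $\Phi_{p_x,x}(\frac18\mathbb D^2)$. On this polydisc, $\lambda_1^0\preceq x$, $|Y|\preceq1/x$ and $|Y_N|\preceq1$. Lemmas 1 and 6 therefore give
$$|\nabla_{\bar N}b|\preceq1,\qquad|\nabla_{\bar L}b+\lambda_1^0Y_L|\preceq x^{1/2}.\tag{7.3}$$

By (I), $\lambda_1^0$ varies by $\preceq x\varepsilon^{2\gamma}\le\varepsilon^{1+\gamma}$ on $\Phi_{p_x,x}(\varepsilon^{2\gamma}\mathbb D^2)$. So $\lambda_1^0\ge\varepsilon/2\ge\delta_1^{3/2}$ there, and (7.1) applies. By (I) again,
$$|\nabla_{\bar L}\nabla_{\mathbf n}b(p_x)|\preceq\varepsilon^{-2\gamma}x^{c-1}.$$

Now use the commutator identity
$$\nabla_{\mathbf n}\nabla_{\bar L}b=\nabla_{\bar L}\nabla_{\mathbf n}b+\nabla_{[\mathbf n,\bar L]}b+d(F^*\alpha_2-\alpha_1)(\mathbf n,\bar L)\,b .$$
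The field $[\mathbf n,\bar L]$ is a bounded combination of $\mathbf n,\bar N,L,\bar L$. So the second term is $\preceq x^{c-1}$, by (7.1), (7.3) and (I). The third term is $\preceq x^{-1/2}$, by (3.3) and (4.2).

Differentiate the second estimate in (7.3) using (I). Since $\mathbf n\lambda_1^0=0$ and $\lambda_1^0(p_x)\ge\varepsilon$, we obtain
$$|\nabla_{\mathbf n}Y_L(p_x)|\preceq\varepsilon^{-1-2\gamma}x^{c-1}.$$

Integrate this from $x=\varepsilon$ to $x=x_1$. By Cauchy's estimates, $F'(p_x)N_1(q)=\phi'(x)+O(1)$. So Proposition 10 shows that the integrating factor is $\asymp1$. Thus
$$\varepsilon|Y_L(p)|\preceq\varepsilon/x_1+\varepsilon^{-2\gamma}x_1^c=\varepsilon^\gamma+\varepsilon^{c(1-\gamma)-2\gamma}.$$
The right side is small. This contradicts (7.2) and proves the claim.

**Step 4: conclusion.** Lemma 5, applied to $\log|F'|$, gives $|F'|\lesssim\delta_1^{c'-1}$ on all of $\Omega_1$. So $F$ is Hölder continuous up to the boundary. Theorem 2 completes the proof. ∎
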